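# Nearly Shortest Paths in Logarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Connectivity in undirected graphs can be decided in logarithmic space, but computing distances is NL-complete. Little is known between these two facts. The path found by Reingold's algorithm can be far longer than a shortest one, and no logspace algorithm was known to approximate distances within an arbitrarily small polynomial factor.

We give such an algorithm. For every fixed $\varepsilon>0$, it deterministically finds a path of length at most $d^{1+\varepsilon}$ between two vertices at distance $d$, using $O(\log n)$ bits. In weighted graphs, the ratio is $k^\varepsilon$ whenever some shortest path has $k$ edges. The proof is self-contained and uses neither expanders nor random walks, so it also gives a new proof of Reingold's theorem.

## 1 Introduction

How much memory is needed to find a short path in a graph? Savitch's recursion [Sav70] computes exact distances with $O(\log^2 n)$ bits. For undirected graphs, Reingold [Rei08] showed that $O(\log n)$ bits suffice to find *some* path between two given vertices. His algorithm turns every component into an expander, which discards the metric of the input.

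Exact distances in undirected graphs are NL-complete [Tan07]. Even short distances seem out of reach. Reachability within $k$ steps in a digraph reduces to deciding whether an undirected layered graph has a path of length $k$. A logspace algorithm for this task, with any efficiently computable unbounded $k=k(n)$, could be composed $\log_k n$ times and would improve Savitch's theorem.

This leaves approximation. Tantau [Tan07] began the systematic study of approximation in logarithmic space, with shortest paths as a main example. To our knowledge, the following question about general undirected graphs has remained open.

> *Can a logspace algorithm find a path whose length is polynomial in the distance? Can it achieve the ratio $n^\varepsilon$ for every $\varepsilon>0$?*

We answer both parts positively.

**Theorem 1.** *For every fixed $\varepsilon>0$, there is a deterministic algorithm with $O(\log n)$ bits of work space for the following task. The input is an undirected graph with $n$ vertices, positive integer weights $w$ of $n^{O(1)}$ bits each, and two distinct vertices $s,t$. The algorithm outputs an $s$-$t$-path $P$ or correctly reports that none exists. For every $s$-$t$-path $Q$ with $k$ edges,*
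$$w(P)\le k^{\varepsilon}\, w(Q).$$

As a logspace algorithm, it runs in polynomial time. Taking $Q$ to be a shortest path gives the following.

**Corollary 2.** *Fix $\varepsilon>0$. Distances in weighted undirected graphs can be approximated within a factor $n^\varepsilon$ in logarithmic space. In unweighted graphs, a path of length at most $d(s,t)^{1+\varepsilon}$ can be found in logarithmic space. In particular, distinguishing $d(s,t)\le k$ from $d(s,t)>k^{1+\varepsilon}$ is in L, with $k$ part of the input.*

We do not obtain a constant ratio, and we make no attempt to optimize the dependence of the space on $\varepsilon$.

**Related Work.** Exact shortest paths can be found in logarithmic space in restricted classes. These include series-parallel graphs [JT07], $k$-trees [DDN09], and graphs of bounded degree and block size [Bri15]. Chakraborty, Datta, and Shandilya [CDS26] compute exact distances with the help of a catalytic memory of far more than polylogarithmic size.

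For connectivity, Rozenman and Vadhan [RV05] gave a second proof of Reingold's theorem, also based on expanders. Trifonov [Tri08] obtained $O(\log n\log\log n)$ space without expanders by simulating a parallel contraction algorithm. His approach is the closest to ours. A recent preprint [Ope26] announces $\mathsf L=\mathsf{BPL}$. This does not directly give Theorem 1, since we know of no earlier randomized logspace algorithm with such a guarantee.

We build on several known ideas, all of which are proved here in the form we need.

- Bilò, Chechik, Choudhary, Cohen, Friedrich, and Schirneck [BCC+23] use vicinities of bounded cardinality in a win-win argument: either one can skip ahead along a path, or a pivot is nearby. Lemmas 7 and 8 use this argument.
- Our contraction step is a variant of the subemulators of Andoni, Stein, and Zhong [ASZ20].
- Preparing truncated adjacency lists ahead of time comes from the parallel spanning tree algorithm of Chong, Han, and Lam [CHL01]. Our degree reduction resembles one used for geometric spanners [ADM+95].
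- We navigate implicit graphs by rotation maps, as in [Rei08].
- We compare values with catalytic techniques [BC92, BCK+14, CM20], using only $O(\log n)$ bits that count toward our space.

## 2 Overview

The algorithm contracts the graph in stages. In each stage, a vertex explores up to $h$ hops with a growing radius. If it meets $D$ vertices, it merges with a nearby pivot. If it first runs out of hops, its shortest edge is made much longer. In both cases, the explored vertices are joined to it by shortcuts, so distances grow only by a constant factor. A potential argument shows that $O(\log_D n+\log_h k)$ stages suffice for paths with $k$ edges. For a large constant $h$ and a suitable $D$, this is $O(\varepsilon\log k)$ stages with total distortion $k^{O(\varepsilon)}$.

Each stage may use only $O(\log D)$ bits, which causes three difficulties.

First, contracted vertices have huge degree, so naming one of their edges is too expensive. We replace each contracted graph by a *sketch* of small degree. A sketch that must survive $2^j$ more stages has degree $D^{O(2^j)}$, but it depends only on stages that are $2^j$ steps old. Its long edge names are thus stored only while cheap procedures run.

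Second, $D$ may be a constant, and we must compare vertex names with $O(1)$ new bits per level of recursion. We do so in registers that all levels share.

Third, the pivots of one stage need a seed of $\Omega(\log\log n)$ bits. This is too much when $k$ is close to $n$. In that case we run the algorithm inside itself. The outer run has $D=(\log n)^{\Theta(1)}$. The inner run tries all short seeds, and the win-win argument applies once more. Either the seeds together reveal $D$ nearby vertices, or the computation stays within a set so small that one of the seeds must work.

## 3 Preliminaries

Logarithms are binary. A *scale* is a power of two between $1$ and $n^{O(1)}$. All auxiliary graphs are undirected graphs on $V=[n]$ whose edge *lengths* are scales. We drop loops and keep only the shortest of parallel edges.

For a graph $F$, let $F[x,\ell]$ consist of $x$ and its neighbors via edges of length at most $\ell$. Let $B^h_F(x,\ell)$ be the set of vertices reachable from $x$ by a path with at most $h$ edges and length at most $\ell$.

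**Memory.** The work space has four parts:

- a register holding one vertex, the *position*;
- an $O(\log n)$-bit scratch tape, which is not preserved across procedure calls;
- $O(\log n)$ bits of *shared registers*;
- a stack.

The *cost* of a procedure is the maximum growth of the stack during its execution. Every procedure must work for any initial content of the shared registers. It must restore them and the position, apart from its stated effect.

Procedures are indexed by a constant number of integers. A call pushes only the differences between the indices of caller and callee, in unary. Absolute indices, and seeds stored in older frames, can be recovered on the scratch tape by scanning the stack.

Let $q=\Theta(\log n)$ be odd, at least $\log n$, and larger than four times the logarithm of any scale used. View each vertex as the vector of its $m=O(\log n/\log\log n)$ digits in base $q$. For each modulus $q'\in\{q,q+1,q+2\}$, there are shared registers $\rho\in\mathbb Z_{q'}$, $Z\in\{0,1\}^{\mathbb Z_{q'}}$, and $Y\in\mathbb Z_{q'}^m$. A scale is *available* at cost $c$ if a routine of cost $c$ can add its logarithm to $\rho$, or subtract it.

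**Navigable graphs.** A graph is *navigable* with width $w$ and cost $c$ if the edges at each vertex carry distinct $w$-bit *ports* and the following hold at the current position.

- One can test at cost $c$ whether a port is in use.
- The length of the edge at a given port is available at cost $c$.
- A procedure Move of cost $c$ moves the position along a given port and returns the port of the same edge at the other end.

A *route* is a walk from the current position whose edges may come from several navigable graphs. It is stored as a list of ports and graph indices. The indices are stored as unary differences between consecutive steps, beginning and ending with the index of the procedure that owns the route. A route may also carry a header, which the procedures it calls can read. Its *size* is its number of bits.

Following a route replaces each port by the one that Move returns. This produces the reverse route, which has the same size. Our procedures change the position only by following routes, and every frame keeps the route back to the position at which it was opened.

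**Lemma 3.**
*(i) Two scales available at cost $c$ can be compared at cost $c+O(1)$.*
*(ii) Given two routes of size at most $\lambda$ over graphs of cost at most $c$, one can test at cost $c+O(\lambda)$ whether they end in the same vertex.*

*Proof.* Suppose that we can add an unknown $z$ to $\rho$ and subtract it. To test whether $z$ lies in a fixed interval $J\subseteq\mathbb Z_{q'}$, do the following twice:

> add $z$; read $Z[\rho]$; subtract $z$; flip $Z[\rho+j]$ for all $j\in J$.

This restores all registers and stores only the two bits read. These bits differ exactly if $z\in J$. Taking $z$ to be the difference of two logarithms proves (i).

For (ii), let the routes end in $x$ and $y$. Perform these steps:

1. At $y$, add $\|y\|^2+2\langle Y,y\rangle$ to $\rho$.
2. At $x$, add $\|x\|^2$ to $\rho$ and add $x$ to $Y$.
3. At $y$, subtract $2\langle Y,y\rangle$ from $\rho$.
4. At $x$, subtract $x$ from $Y$.

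The moves between these steps leave the shared registers unchanged. The net effect is to add $\|x-y\|^2$ to $\rho$, and subtraction is analogous. We can thus test whether $\|x-y\|^2$ vanishes modulo each of $q$, $q+1$, and $q+2$. These moduli are pairwise coprime, and their product exceeds $mq^2\ge\|x-y\|^2$. $\square$

**Derived graphs.** A *rule* accepts some routes and assigns each a scale, its *label*. The *derived graph* has an edge between the two ends of each accepted route, with the label as its length.

**Lemma 4.** *Suppose a rule accepts only routes of size at most $\lambda$ over graphs of cost at most $c$. Suppose also that acceptance can be tested, and the label is available, at cost $c+O(\lambda)$. Then the derived graph is navigable with cost $c+O(\lambda)$. Its width can be any $w=O(\lambda)$ such that $2^w$ bounds the degree.*

*Proof.* For each neighbor of the position, consider the routes to it that are accepted or whose reverse is accepted. Its *representative* is the lexicographically first such route of minimum label. Ports number the representatives in lexicographic order. By Lemma 3, a constant number of nested loops over routes finds the representative of a given port, if there is one. This gives the first two operations.

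Move follows the representative. At the new position, it finds the port whose representative ends in the same vertex as the reverse route. It returns this port and discards the route. $\square$

Recursively replacing edges by their representatives *expands* an edge into a walk in an underlying graph $H$. A graph has *stretch* $\sigma$ over $H$ if every edge of length $\ell$ expands, in either direction, into a walk of length at most $\sigma\ell$. Move can print the expansion by passing a flag to the moves along the representative.

**Hashing.** Let $B\ge2$ be a power of two. Take a field of characteristic two and size $\Theta(B^6\log n)$, at least $B^6\lceil\log(n+1)\rceil$. Regard the bits of a vertex $x$ as the coefficients of a polynomial. For a seed $\theta=(\xi,a,b)$ of field elements, let $f_\theta(x)\in[B]$ be given by the first $\log B$ bits of $a\cdot x(\xi)+b$.

The seed has $O(\log B+\log\log n)$ bits, and each value is uniform. For any set of at most $B^2$ vertices, the elements $x(\xi)$ are distinct with probability at least $1-B^{-2}$. For such $\xi$, the hash values are pairwise independent.

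## 4 Contraction Along Vicinities

Let $D\ge2^{16}$ be a power of four and $h\ge2^{64}$ a power of two. Let $1\le\alpha\le h^{1/16}$ and $\lambda\ge\log(Dh)$.

A *$(D,h)$-vicinity graph* of $H$ with *cap* $\omega$ is a graph $X$ with lengths at most $\omega$ such that, for all vertices $x$ and scales $\ell\le\omega$,
$$|X[x,\ell]|\ge D\qquad\text{or}\qquad X[x,\ell]\supseteq B_H^h(x,\ell).\tag{1}$$
A *vicinity routine* with stretch $\alpha$ and overhead $\lambda$ provides such a graph for every cap and every navigable $H$ of width $\log(8D^2)$. The graph $X$ must have stretch $\alpha$ over $H$, width at most $\lambda$, and cost at most $\lambda$ more than $H$.

We also use sets $A_0,A_1,\dots\subseteq V$ of *pivots*, whose membership can be tested on the scratch tape. We call them *random* if they are mutually independent and each satisfies two conditions. It contains any fixed vertex with probability $D^{-1/2}$, and it misses any fixed set of $D$ vertices with probability at most $2D^{-1/2}$. By Chebyshev's inequality, this holds for independent sampling. It also holds for the sets $f_\theta^{-1}(1)$ with $B=\sqrt D$ and independent seeds.

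**Theorem 5.** *Fix a vicinity routine. Let $G_0$ be navigable with width $w_0$, cost $c_0$, and lengths in $[\Delta/L,\Delta]$, where $\Delta$ and $L$ are scales. For $N\ge2$, put*
$$T=\left\lceil \frac{8\log(2N)}{\log D}+\frac{16\log(2L)}{\log h}\right\rceil.$$
*Any pivot sets $A_0,\dots,A_{T-1}$ define a family of navigable graphs, the* run, *and a procedure* Search. *This procedure follows, one after another, routes of at most $2T+2$ edges in these graphs. The following hold.*

*(a) All procedures have cost at most $c_0+O(w_0+T\lambda)$.*

*(b) Every edge of the run expands into a walk in $G_0$ of length at most $4\Delta(160\alpha)^T$.*

*(c) If $G_0$ has at most $N$ non-isolated vertices, then random pivots are* good *with probability at least $1/2$. This means that Search, started at any vertex, reaches all vertices within distance $2\Delta$ in $G_0$.*

We define graphs $G_1,\dots,G_T$, where $G_i$ has lengths at most $\omega_i=2\Delta\cdot16^i$. These graphs appear only in the analysis. The algorithm accesses them through sketches.

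**Sketches.** A vertex is *$(\ell,M)$-dense* in $G_i$ if it lies in a set $G_i[z,\ell]$ of size at least $M$. A *sketch of order $M$* for $G_i$ is a pair $(R,C)$ of graphs with lengths at most $\omega_i$ that satisfies the following for all $x$ and $\ell$.

- **(S1)** $R[x,\ell]\subseteq G_i[x,\ell]$.
- **(S2)** Both ends of an edge of $C$ of length $\ell$ are $(\ell,M)$-dense in $G_i$.
- **(S3)** $R[x,\ell]=G_i[x,\ell]$, or $|R[x,\ell]|\ge M$, or $|C[x,\ell]|\ge M$.

Section 5 constructs a sketch of order $D$ for $G_i$ whose union $H_i=R\cup C$ has degree at most $8D^2$. It depends only on the stages before $i$. By (S3),
$$|H_i[x,\ell]|\ge D\qquad\text{or}\qquad H_i[x,\ell]\supseteq G_i[x,\ell].\tag{2}$$
Let $\mu_i(x)$ be the length of the shortest edge at $x$ in $G_i$, or $\infty$ if $x$ is isolated. By (S1), (S2), and (2), it is also the length of the shortest edge at $x$ in $H_i$.

**One stage.** We omit the index $i$ where it is clear. Let $X=X_i$ be the vicinity graph of $H=H_i$ with cap $\omega=\omega_i$. The *radius* $r(x)$ is the least scale $\ell\le\omega$ for which some $y\in X[x,\ell]$ satisfies
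$$|X[y,\ell]|\ge D\qquad\text{or}\qquad h\,\mu(y)\le\ell.$$
If there is no such scale, $x$ is *finished* and $r(x)=\infty$. Otherwise, the first such $y$ is the *anchor* $a(x)$. Here and below, a set $X[v,\ell]$ is ordered with $v$ first and then by ports.

An unfinished vertex $x$ is *rich* if $|X[a(x),r(x)]|\ge D$, and *poor* otherwise. If $x$ is rich, $x\notin A_i$, and $X[a(x),r(x)]$ contains a vertex of $A_i$, then the *parent* $\pi(x)$ is the first such pivot. Every other unfinished vertex is its own parent.

The anchor of $x$ also witnesses $r(\pi(x))\le r(x)$. In particular, $\pi(x)$ is unfinished and is its own parent. Every vertex is within two edges of $X$ from its parent, so a parent has at most $\Phi=4^{\lambda+1}$ children.

The *image* of an edge $xy$ of length $\ell$ is the edge $\pi(x)\pi(y)$ of length $\max\{\ell,r(x),r(y)\}$. Edges with a finished end have no image. We define $G_{i+1}$ as the image of $G_i\cup X_i$.

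The *link graph* $\Pi_i$ joins each $x$ with $\pi(x)\neq x$ to $\pi(x)$. It is derived from the route through the anchor, with label $r(x)$.

These objects are cheap to compute. Let $\kappa(y)$ be the length of the $(D-1)$-th shortest edge of $X$ at $y$, or $\infty$ if there is none. Then $r(x)$ is the minimum over $y\in X[x,\omega]$ of
$$\max\{\text{length of }xy,\ \min\{\kappa(y),h\mu(y)\}\},$$
provided this is at most $\omega$. For $y=x$, read the length of $xy$ as $1$. By Lemmas 3 and 4, the radii, the parents, and $\Pi_i$ all cost at most $O(\lambda)$ more than $H_i$.

**Lemma 6.** *If $x$ is $(\ell,D)$-dense in $G_i$ and $\ell\le\omega$, then $r(x)\le\ell$.*

*Proof.* Let $x\in G_i[z,\ell]$, where this set has size at least $D$. By (2) and (1), $|X[z,\ell]|\ge D$. If $|X[x,\ell]|\ge D$, we are done. Otherwise, (1) and (2) give $X[x,\ell]\supseteq H[x,\ell]\supseteq G_i[x,\ell]$, which contains $z$. $\square$

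**Lemma 7.** *Let $\ell\le\omega$ be a scale with $\ell<r(x)$. Every path in $G_i$ from $x$ of length at most $\ell$ ends in $X[x,\ell]$.*

*Proof.* The set $X[x,\ell]$ has fewer than $D$ elements, so it contains $B_H^h(x,\ell)$. Each of its vertices $y$ has $\mu(y)>\ell/h$.

Let the path be $x=x_0,x_1,\dots$. We show by induction that $j<h$ and that its first $j$ edges occur in $H$ with no greater length. Suppose this holds for $j$, and let the next edge have length $\ell'$. Then $H[x_j,\ell']\subseteq B_H^h(x,\ell)$ has fewer than $D$ elements, so it contains $x_{j+1}$ by (2). The vertices $x_0,\dots,x_j$ lie in $X[x,\ell]$. Hence the first $j+1$ edges each have length more than $\ell/h$, and $j+1<h$. $\square$

**Lemma 8.** *Suppose $u$ and $v$ have distance at most $\omega_i$ in $G_i$. Then they are joined by at most two edges of $X_i$, or their parents exist and have distance at most $\omega_{i+1}$ in $G_{i+1}$.*

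*Proof.* Let $x_0,\dots,x_m$ be a shortest $u$-$v$-path. If it contains a finished vertex $z$, then $u,v\in X[z,\omega]$ by Lemma 7.

Otherwise, we choose waypoints on the path, starting with $x_0$. From a waypoint $x_j$ with $j<m$, let $x_{j'}$ be the last vertex within path distance $r(x_j)/2$. The next waypoint is $x_{\max\{j',j+1\}}$. By Lemma 7, it is joined to $x_j$ by an edge of the path or by an edge of $X$ of length at most $r(x_j)$.

The second waypoint after $x_j$, if it exists, lies beyond $x_{j'}$. So $r(x_j)$ is less than twice the path distance to that waypoint. Each path edge is counted at most twice in this way, and the last two radii are at most $\omega$ each. The radii of all waypoints therefore sum to at most $6\omega$. The images of the connecting edges have total length at most $\omega+2\cdot6\omega\le\omega_{i+1}$. $\square$

**Lemma 9.** *If $G_0$ has at most $N$ non-isolated vertices and the pivots are random, then $G_T$ has no edges with probability at least $1/2$.*

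*Proof.* Put $p=2\log D/\log h$, so that $h^p=D^2$. Both $\alpha^p$ and $16^p$ are at most $D^{1/8}$. Let $\Psi_i=\sum_x\mu_i(x)^{-p}$.

Condition on the pivots of the stages before $i$. This fixes $H$, $X$, and all radii and anchors. A non-isolated vertex $z$ of $G_{i+1}$ is its own parent. Every edge at $z$ is at least as long as the radius of one of its children, so $\mu_{i+1}(z)\ge r(z)$.

A poor vertex $z$ has $r(z)\ge h\mu_i(a(z))$. The poor vertices with a common anchor $y$ all lie in $X[y,\ell]$, where $\ell$ is the largest of their radii. This set has fewer than $D$ elements. Poor vertices thus contribute at most $Dh^{-p}\Psi_i=\Psi_i/D$ to $\Psi_{i+1}$.

A rich vertex $z$ has an edge of length at most $r(z)$ in $X$. This edge expands into a walk in $H$, so $r(z)\ge\mu_i(z)/\alpha$. The vertex is its own parent with probability at most $3D^{-1/2}$. Altogether,
$$\mathbb E[\Psi_{i+1}]\le\big(D^{-1}+3\alpha^pD^{-1/2}\big)\Psi_i\le4D^{-3/8}\Psi_i.$$
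Thus $\omega_i^p\Psi_i$ shrinks in expectation by a factor $4D^{-1/4}\le D^{-1/8}$ per stage. Initially it is at most $N(2L)^p$. By the choice of $T$, we get $\mathbb E[\omega_T^p\Psi_T]\le1/2$. If $G_T$ has an edge, then $\omega_T^p\Psi_T\ge1$. $\square$

**The search.** For each $i\le T$, Search follows all routes of the following form:

1. at most one edge from each of $\Pi_0,\dots,\Pi_{i-1}$, in this order;
2. at most two edges of $X_i$, or none if $i=T$;
3. at most one edge from each of $\Pi_{i-1},\dots,\Pi_0$, in this order.

These routes have size $O(T\lambda)$. Suppose $G_T$ has no edges, and apply Lemma 8 repeatedly to two vertices within distance $2\Delta$. Either their ancestors are joined by at most two edges of some $X_i$, or their ancestors after $T$ stages coincide. In both cases, Search finds a route between them. With Lemma 9, this proves Theorem 5(c), given the sketches.

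## 5 A Hierarchy of Sketches

We construct the sketches with two operations. One carries a sketch through a stage, and the other reduces its degree. Note that a sketch of some order is also a sketch of every smaller order.

**Lemma 10.** *Let $M\ge D$, and let $(R,C)$ be a sketch of order $\Phi M$ for $G_i$. Let $R'$ be the image of $R\cup X_i$, and $C'$ the image of $C$. Then $(R',C')$ is a sketch of order $M$ for $G_{i+1}$.*

*Proof.* Property (S1) is immediate. For the others we use one observation. Let $F$ be any graph and $\ell\le\omega_i$. Suppose $F[z,\ell]$ has at least $\Phi M$ elements, all of which are $(\ell,D)$-dense in $G_i$. By Lemma 6, their radii are at most $\ell$. Their parents, of which there are at least $M$, therefore lie in $F'[\pi(z),\ell]$, where $F'$ is the image of $F$.

Taking $F=G_i$ shows that the parent of an $(\ell,\Phi M)$-dense vertex is $(\ell,M)$-dense in $G_{i+1}$. Images of edges are never shorter than the edges themselves, so (S2) follows.

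For (S3), suppose that $R'[u,\ell]$ misses a vertex of $G_{i+1}[u,\ell]$. The missing edge is the image of an edge $xy$ of $G_i$ of length $\ell_0\le\ell$, with $\pi(x)=u$ and $y\notin R[x,\ell_0]$. By (S3), one of $R[x,\ell_0]$ and $C[x,\ell_0]$ has at least $\Phi M$ elements. These are $(\ell_0,D)$-dense, by (S1) or (S2) respectively. The observation shows that $R'[u,\ell]$ or $C'[u,\ell]$ has at least $M$ elements. $\square$

**Thinning.** Let $F$ be navigable and $M$ an integer. Each vertex sorts its neighbors by edge length, breaking ties by ports, and *selects* the first $M$ of them (all, if there are fewer). For each vertex $z$, list the vertices $x_1,x_2,\dots$ that select $z$, in the order in which $z$ sorted them. We derive two graphs.

- $F^-$ contains the edges $zx_j$ with $j\le M$.
- $F^+$ contains a *chord* $x_jx_{j'}$ whenever $j>M$ and $j-M\le j'<j$. Its route goes through $z$, and its label is the length of $zx_j$.

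Each vertex appears in at most $M$ lists. Hence $F^-$ has degree at most $2M$, and $F^+$ has degree at most $2M^2$. Both have stretch $2$ over $F$. If $F$ has width $w$, then by Lemma 4 their cost exceeds that of $F$ by $O(w+\log M)$.

**Lemma 11.** *If $(R,C)$ is a sketch of order $M$, then so is $(R^-,\,R^+\cup C^-\cup C^+)$. The union of these graphs has degree at most $8M^2$.*

*Proof.* The degree bound and (S1) are clear.

For (S2), the ends of a chord of $R^+$ of length $\ell$ lie in a set $R[z,\ell]$ of size more than $M$. They are dense by (S1). Each end of an edge of $C^-\cup C^+$ of length $\ell$ has an edge of length at most $\ell$ in $C$. It is dense by (S2).

For (S3), fix $F\in\{R,C\}$, a vertex $x$, and a scale $\ell$. If $x$ selected an edge of length at most $\ell$ that is missing from $F^-$, then $x$ has $M$ chords of length at most $\ell$. Otherwise, $F^-[x,\ell]$ equals $F[x,\ell]$ or contains $M$ selected neighbors. So
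$$F^-[x,\ell]=F[x,\ell],\quad\text{or}\quad|F^-[x,\ell]|\ge M,\quad\text{or}\quad|F^+[x,\ell]|\ge M.$$
Apply this to $R$ in the first two cases of (S3), and to $C$ in the third. $\square$

**Construction.** Let $M_j=D\Phi^{2^j-1}$, so that $M_{j+1}=M_j\Phi^{2^j}$ and $\log M_j=O(2^j\lambda)$. We define a sketch $S(i,j)$ of order $M_j$ for $G_i$.

- $S(0,j)$ is obtained by thinning $(G_0,\emptyset)$ with $M=M_j$.
- For $i>0$, put $i'=\max\{0,i-2^j\}$. Carry $S(i',j+1)$ through the stages $i',\dots,i-1$ by Lemma 10. Then thin the result with $M=M_j$.

Stage $i$ uses $S(i,0)$, which has order $D$. The sketch $S(i,j)$ depends only on the stages before $i$, so induction on $i$ shows that all sketches are valid. Each has width $O(2^j\lambda)$.

The passage from $i'$ to $i$ is a *single* application of Lemma 4 for each of the two graphs. An accepted route has three parts:

1. It descends from parents to children through the stages $i-1,\dots,e$, for some $e\ge i'$. It stays in place where a vertex is its own parent.
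2. It takes one edge. This is an edge of the corresponding graph of $S(i',j+1)$ if $e=i'$, or, for the graph $R$ only, an edge of $X_e$.
3. It ascends from children to parents through the stages $e,\dots,i-1$.

The rule checks the parent relations. The label is the maximum of the length of the middle edge and the radii along the two chains. These routes have size $O(2^j\lambda)$, and they produce exactly the iterated images in Lemma 10.

**Stretch.** We claim that $S(i,j)$ has stretch $\sigma_i=2(10\alpha)^i$ over $G_0$. This holds for $i=0$. If it holds at stage $e$, then $X_e$ has stretch $\alpha\sigma_e$, and $\Pi_e$ has stretch $2\alpha\sigma_e$.

Taking the image of an edge of stretch at most $\alpha\sigma_e$ adds at most two links, each no longer than the new edge. The image therefore has stretch at most $5\alpha\sigma_e=\sigma_{e+1}/2$. By induction, the graphs that are thinned to give $S(i,j)$ have stretch at most $\sigma_i/2$. Thinning at most doubles this, which proves the claim.

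Every edge of the run thus expands into a walk of length at most $\sigma_T\omega_T=4\Delta(160\alpha)^T$. This is Theorem 5(b).

**Space.** Let $b$ be a sufficiently large constant, and let $\gamma_0=c_0+bw_0$. For $i\ge1$, let $\gamma_i$ be the maximum of $\gamma_0$ and the costs of all vicinity graphs, link graphs, radii, and parent tests of the stages before $i$. Let $\beta(i,j)$ be the cost of $S(i,j)$. Then
$$\begin{aligned}
\beta(0,j)&\le\gamma_0+b\,2^j\lambda,\\
\beta(i,j)&\le\max\{\beta(i',j+1),\gamma_i\}+b\,2^j\lambda,\\
\gamma_{i+1}&\le\max\{\gamma_i,\beta(i,0)\}+b\lambda.
\end{aligned}$$

The sketches behind $S(i,0)$ are $S(i_j,j)$, where $i_j=\max\{0,i+1-2^j\}$ and $j$ runs up to the first index with $i_j=0$. For all these $j$, we have $2^j\le2(i+1-i_j)$. Unrolling the recurrence gives
$$\beta(i,0)\le\max_j\big(\gamma_{i_j}+2^{j+1}b\lambda\big)\le\max_j\big(\gamma_{i_j}+4b(i+1-i_j)\lambda\big).$$
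By induction, $\gamma_i\le\gamma_0+5bi\lambda$. Search adds $O(T\lambda)$ bits. This proves (a) and completes the proof of Theorem 5. The space bound does not use property (1) or any property of the pivots. $\square$

## 6 Short Paths in Logarithmic Space

It remains to provide vicinity routines and to remove the randomness. Fix a small $\delta>0$. The notation $O_\delta$ hides constants that depend on $\delta$, while $O$ hides absolute constants. We assume that $n$ is large in terms of $\delta$, since smaller inputs can be solved exhaustively.

**Lemma 12.** *There is a vicinity routine with stretch $4$ and overhead $O(h\log D)$.*

*Proof.* Consider a route of at most $h$ edges in $H$ whose longest edge has length $\ell^*$. Sum the lengths that are at least $\ell^*/h$. By Lemma 3, this sum can be computed as an $O(\log h)$-bit multiple of $\ell^*/h$. Round it down to a power of two to get the label. The length of the route lies between the label and four times the label.

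Accept the route if its label is at most the cap. The derived graph always satisfies the second alternative in (1). $\square$

**The basic run.** Given $N$ and a power of two $L$ with $2\le L\le N^2$, put $\tau=\lceil\delta\log L\rceil$. Let $D$ be the least power of four that is at least $\max\{2^{16},N^{1/\tau}\}$. Let $h$ be the least power of two that is at least $\max\{2^{64},2^{1/\delta}\}$. The *basic run for $(N,L)$* is Theorem 5 with these parameters and the routine of Lemma 12. It satisfies
$$T=O(\tau),\qquad\tau\log D=O(\log N),\qquad T\lambda=O_\delta(\log N).$$
Any route of $O_\delta(\tau)$ edges in this run expands into a walk of length
$$O_\delta(\tau)\cdot4\Delta\cdot640^T=O_\delta(L^{c\delta})\,\Delta\tag{3}$$
for an absolute constant $c$. We pad all ports of the run to at least $\log D$ bits, which preserves these bounds.

**Vicinities with many hops.** Let $K$ be the largest power of four that is at most $(\log n)^{1/6}$.

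**Lemma 13.** *Let $h\le K^2$ be a power of two with $h\ge2^{64}$. There is a routine for $(K,h)$-vicinity graphs with stretch $O_\delta(h^{c\delta})$ and overhead $O_\delta(\log K)$ that reads a global table of $O(\log n)$ bits. The bounds on stretch and overhead hold for every table. For at least one table, (1) holds for all inputs.*

*Proof.* Let $H$ and the cap $\omega$ be given. For a scale $\Delta\le\omega$, obtain $H_\Delta$ from $H$ by deleting the edges longer than $\Delta$ and raising all other lengths to at least $\Delta/h$. The ports are unchanged. A path in $H$ with at most $h$ edges and length at most $\Delta$ has length at most $2\Delta$ in $H_\Delta$.

We apply the basic run for $(K,h)$ to $G_0=H_\Delta$. This run is well-defined even though $H_\Delta$ may have many more than $K$ non-isolated vertices. Denote its parameters by $D'$, $T$, and $\tau$.

*The table.* It has $K^3+1$ rows, each a sequence of $T$ subsets of $[K^2]$. Since $T=O(\log K)$, it takes $O(\log n)$ bits.

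A *small instance* consists of a scale $\Delta$ and a graph on at most $K$ vertices from $[K^2]$, with lengths in $[\Delta/h,\Delta]$ and ports of the same width as $H$. There are $2^{O_\delta(K^2\log K)}\le2^{K^3}$ small instances. By Theorem 5(c), an independently sampled row is a good sequence of pivot sets for a fixed instance with probability at least $1/2$. By a union bound, some table has a good row for every small instance. We prove (1) for such a table.

*The graph $X$.* A *key* consists of a scale $\Delta\le\omega$, a seed $\theta$ for a hash function $f_\theta\colon V\to[K^2]$, and the index of a row. It has $O_\delta(\log K)$ bits. The key specifies a run on $H_\Delta$ whose pivot sets are the preimages of the row's sets under $f_\theta$.

Our rule accepts every route that has a key as its header, uses graphs of that run (including $H_\Delta$), and has size at most $\Lambda$. The label is $\Delta$. The bound $\Lambda=O_\delta(\log K)$ is chosen below.

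By Theorem 5(a) and Lemma 4, the derived graph $X$ has overhead $O_\delta(\log K)$. An accepted route has at most $\Lambda/\log D'=O_\delta(\tau)$ edges, so (3) gives the stretch.

*Locality.* Start Search at a vertex $x$, and treat the procedures of $H_\Delta$ as oracles of cost zero. By Theorem 5(a), the stack never holds more than $O_\delta(\log K)$ bits. Each frame holds the route back to the position at which it was opened. At any oracle call, these routes concatenate to a route between $x$ and the current position.

The concatenation has size $O_\delta(\log K)$. Indeed, the index difference at each junction is at most the sum of the differences stored in the frames involved. Choose $\Lambda$ so that this route is accepted even after one more edge of $H_\Delta$ is appended, and so that all routes followed by Search are accepted. Then the following holds for every key with scale $\Delta$.

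> Every edge of $H_\Delta$ that Search queries has both ends in $X[x,\Delta]$, and every vertex that Search reaches lies in $X[x,\Delta]$.

*Property (1).* Let $U=X[x,\Delta]$. This set does not depend on any particular seed or row. Suppose that $|U|<K$ and that $U$ does not contain $B_H^h(x,\Delta)$. Follow a witnessing path from $x$ to its first vertex $y\notin U$. Let $J$ be the subgraph of $H_\Delta$ induced by $U\cup\{y\}$, with the inherited ports. Then $J$ has at most $K$ vertices, and $d_J(x,y)\le2\Delta$.

Some $f_\theta$ is injective on $U\cup\{y\}$, because a random seed fails with probability at most $K^{-4}+1/2<1$. It maps $J$ to a small instance, for which the table has a good row. The run depends on vertex names only through equality tests and pivot membership. With this key, Search on $J$ therefore reaches $y$ from $x$.

By locality, all oracle calls made by Search on $H_\Delta$ have the same answers in $J$. The two executions coincide, so Search on $H_\Delta$ reaches $y$ as well. Locality now gives $y\in U$, a contradiction. $\square$

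We restate the main theorem and prove it.

**Theorem 1.** *For every fixed $\varepsilon>0$, a deterministic logspace algorithm finds an $s$-$t$-path $P$, if one exists, with $w(P)\le k^\varepsilon w(Q)$ for every $s$-$t$-path $Q$ with $k$ edges.*

*Proof.* We enumerate polynomially many candidate walks and keep the lightest. Fix a path $Q$ with $k\ge2$ edges. We show that one candidate has weight $O_\delta(k^{O(\delta)})\,w(Q)$.

**Rounding.** Enumerate powers of two $L$ and $W$, storing their exponents. For one choice, $k\le L<2k$ and $2w(Q)\le W<4w(Q)$.

Delete all edges of weight more than $W$. Give every other edge $e$ the least power of two that is at least $\max\{1,w(e)L/W\}$ as its length. Call the result $G_0$, and put $\Delta=L$.

Using the name of the other endpoint as the port, $G_0$ is navigable with width and cost $O(\log n)$. Its lengths lie in $[1,L]$, and $Q$ has length at most $2\Delta$. A walk of length $\sigma\Delta$ in $G_0$ has weight at most $\sigma W$.

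Assume $\delta\le1/(32c)$. Let $h_1\ge2^{64}$ be a constant such that the stretch $\alpha$ in Lemma 13 satisfies $160\alpha\le h^{2c\delta}$ for all $h\ge h_1$. We distinguish two cases.

**Few hops: $L^{\log K/\log n}<h_1$.** Use the basic run for $(n,L)$, which has cost $O_\delta(\log n)$. Here
$$T=O(\tau)=O_\delta(\log n/\log\log n).$$
Choose the pivots of each stage with a separate hash seed. The seeds take $T\cdot O(\log D+\log\log n)=O_\delta(\log n)$ bits in total, so we can enumerate them all. By Theorem 5(c), Search reaches $t$ from $s$ for some choice. By (3), the route expands into a walk of length $O_\delta(L^{c\delta})\Delta$.

**Many hops: $L^{\log K/\log n}\ge h_1$.** Let $h$ be the least power of two that is at least $L^{\log K/\log n}$. Since $L\le2n$, we have $h\le K^2$. Apply Theorem 5 with $N=n$, $D=K$, and the routine of Lemma 13, whose stretch satisfies $\alpha\le h^{1/16}$. Then
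$$T=O(\log n/\log K)\qquad\text{and}\qquad T\log h=O(\log L).$$
The cost is $O(\log n+T\lambda)=O_\delta(\log n)$. The pivot seeds take $T\cdot O(\log K)=O(\log n)$ bits. We enumerate all seeds and all tables. For some choice, Search reaches $t$ from $s$. The route expands into a walk of length at most
$$(2T+2)\cdot4\Delta\,h^{2c\delta T}=O_\delta(L^{O(\delta)})\,\Delta.$$

In both cases, all caps and lengths are at most $n^{O_\delta(1)}$, as the shared registers require.

**Reporting the path.** For each choice of the enumerated parameters, the candidate is the expansion of the first route from $s$ to $t$ that Search finds, if any. Whatever the seeds and the table, it is a walk in the input graph.

Choose $\delta$ so that the exponent $O(\delta)$ above is at most $\varepsilon/2$. Then some candidate has weight at most $k^\varepsilon w(Q)$ whenever $k$ exceeds a constant $k_0=k_0(\varepsilon)$. We add all $s$-$t$-paths with at most $k_0$ edges as further candidates. If there is no candidate, then $s$ and $t$ are disconnected.

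Each candidate is printed by a logspace transducer. Iterated addition and comparison of integers are in logspace, and logspace transducers compose. We can therefore select the lightest candidate. Finally, we turn it into a path by always continuing from the last occurrence of the current vertex. This does not increase the weight. $\square$

## 7 Open Problems

Theorem 1 leaves several questions.

- Can undirected distances be approximated within a constant factor in logarithmic space? Our algorithm loses a constant factor in every stage. Even the ratio $n^{o(1)}$ remains open.
- Can sparse spanners with polylogarithmic stretch be constructed in logarithmic space by similar contractions?
- Our running time is a polynomial of enormous degree. How fast can a logspace algorithm achieve the ratio $n^\varepsilon$?
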